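\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acor}[atheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
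\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}

\title[Determinantal syzygies in positive characteristic]{The syzygies of determinantal ideals in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D02, 05E45 (primary), 13C40, 20C30, 20C08 (secondary)}
\keywords{Determinantal ideals, matching complexes, chessboard complexes, Brauer categories, inductive resolutions}

\begin{document}

\begin{abstract}
We show that for every prime $p$ and every $t\geq2$, the ideal of $t\times t$ minors of a large generic matrix has different Betti numbers in characteristics $p$ and $0$. Hashimoto proved this for $p=3$. We also show that the homology of chessboard complexes contains $p$-torsion for every prime $p$. For odd $p$ we find the first degree in which each matching complex has mod $p$ homology, and so obtain the $p$-torsion predicted by Jonsson. The proofs express all of these groups as $\Tor$-groups over Brauer categories, and combine exact sequences resembling the \emph{inductive resolutions} of Boyd, Hepworth and Patzt with modular branching rules.
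\end{abstract}

\maketitle

\section{Introduction}

The minimal free resolution of a generic determinantal ideal has been known in characteristic zero since the work of Lascoux~\cite{Las}, but it is unknown in positive characteristic. For minors of the three largest sizes the Betti numbers do not depend on the field, by results of Eagon--Northcott~\cite{EN}, Akin--Buchsbaum--Weyman~\cite{ABW} and Hashimoto~\cite{Has91}. For all smaller sizes $t\geq2$, Hashimoto~\cite{Has90} discovered that there are extra syzygies in characteristic $3$; see also Roberts--Weyman~\cite{RW}. This leaves the problem of deciding which primes are exceptional in this way. In this paper we prove that they all are.

Let $X$ be an $m\times n$ matrix of indeterminates, let $k$ be a field, and let $I_t\subseteq k[X]$ be the ideal generated by the $t\times t$ minors. The \emph{Betti numbers} are
\[
\beta_{d,a}(k)=\dim_k\Tor^{k[X]}_d(k[X]/I_t,k)_a .
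\]
They satisfy $\beta_{d,a}(\F_p)\geq\beta_{d,a}(\Q)$. Lascoux's resolution (see \cite[Section~6.1]{Wey}) shows that
\begin{equation}\label{eq:lascoux}
\beta_{d,a}(\Q)\neq0\quad\Longrightarrow\quad a=d+(t-1)s\ \text{ and }\ d\geq s^2\ \text{ for some integer }s\geq0.
\end{equation}

\begin{atheorem}\label{thmA}
Let $t\geq2$ and let $p$ be any prime. Choose a power $\ell$ of $p$ with $\ell>t$, and put $r=\lceil(\ell-t+3)/2\rceil$. If $m,n\geq r(r+t-1)-1$, then there are $d$ and $a$ such that
\[
\beta_{d,a}(\F_p)\neq0\qquad\text{and}\qquad\beta_{d,a}(\Q)=0 .
\]
\end{atheorem}

For $t=2$ and $\ell=3$ this is Hashimoto's example of a $5\times5$ matrix.

The same problem has a long history in topological combinatorics, surveyed by Wachs~\cite{Wac}. The \emph{matching complex} $M_n$ is the simplicial complex whose simplices are the sets of disjoint edges in the complete graph on $n$ vertices. The \emph{chessboard complex} $M_{m,n}$ is defined in the same way from the complete bipartite graph. Their homology groups are the multilinear parts of the syzygies of the $2\times2$ minors of a symmetric matrix (for $n$ even) and of a generic matrix (for $m=n$), respectively~\cite{RR}. Our second result locates extra syzygies for $t=2$.

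\begin{atheorem}\label{thmB}
Let $1\leq u\leq v$, and suppose that $u+v+1$ is a power of the prime $p$. Let $r\geq u$ and put $d=(u+v)r-uv$. Then
\[
\widetilde H_{d-1}(M_{d+r,\,d+r};\F_p)\neq0 .
\]
If $r>v$, then the corresponding rational group vanishes, so that the integral homology of this chessboard complex has $p$-torsion.
\end{atheorem}

Thus for $2\times2$ minors the $r$-th row of the Betti table begins at $d=r^2$ in characteristic zero, while in every positive characteristic its starting point is bounded by a linear function of $r$.

For matching complexes we obtain an exact answer. Given an odd prime $p$ and $r\geq0$, put
\[
n_p(r)=\begin{cases}r^2&\text{if }r\leq(p+1)/2,\\ pr-(p^2-1)/4&\text{if }r\geq(p-1)/2.\end{cases}
\]

\begin{atheorem}\label{thmC}
Let $p$ be an odd prime and let $n\geq3$. Let $r$ be the largest integer with $r\equiv n\pmod 2$ and $n_p(r)\leq n$. Then the least degree in which $\widetilde H_\ast(M_n;\F_p)$ is non-zero is $(n-r)/2-1$.
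\end{atheorem}

Bouc~\cite{Bou} showed that $\widetilde H_{(n-r)/2-1}(M_n;\Q)$ is the sum of the Specht modules of the self-conjugate partitions of $n$ with $r$ diagonal boxes. For $r\geq1$ it is therefore non-zero exactly when $n\geq r^2$. Comparing this with Theorem~\ref{thmC}, using universal coefficients, gives the following.

\begin{acor}\label{corD}
Let $p$ be an odd prime and put $r=(p+3)/2$. Then the finite group
\[
\widetilde H_{\binom r2-2}(M_{r^2-2};\Z)
\]
has an element of order $p$. Moreover, the integral homology of $M_n$ has $p$-torsion for all sufficiently large $n$.
\end{acor}

For $p=3$, Theorem~\ref{thmC} was known through the work of Bouc~\cite{Bou}, Bj\"orner--Lov\'asz--Vre\'cica--\v Zivaljevi\'c~\cite{BLVZ} and Shareshian--Wachs~\cite{SW}, together with calculations for small $n$. Andersen~\cite{And} found extra syzygies for symmetric matrices in characteristic $5$. Jonsson~\cite{Jon09,Jon10} then detected, largely by computer, torsion of order $5$, $7$, $11$ and $13$ in $M_{14}$, $M_{23}$, $M_{47}$ and $M_{62}$, and conjectured that the pattern continues. These are the first cases of Corollary~\ref{corD}. Small chessboard complexes have also been treated by computer~\cite{DHSW}. We know of no earlier result, for any of the three families, that applies to infinitely many primes. We do not decide whether matching complexes have $2$-torsion, and we do not determine the exponents of the torsion groups.

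\subsection{Outline, and comparison with earlier work}
Our exact sequences resemble those in the technique of inductive resolutions, introduced by Boyd--Hepworth~\cite{BH} and developed for the Brauer and partition algebras by Boyd--Hepworth--Patzt~\cite{BHP21,BHP23}. In \cite[Section~4]{BHP23} a quotient $\mathrm P_n/J_X$ of the partition algebra is resolved by the quotient $\mathrm P_n/J_{X-\{x\}}$, in which one node is left unconstrained, together with modules that record what this node is joined to. Induction then shows that the higher $\Tor$-groups vanish.

In Section~\ref{sec:brauer} we express determinantal syzygies as $\Tor$-groups of the analogous quotients of a Brauer category. Section~\ref{sec:branching} recalls the branching rules that we need, and Section~\ref{sec:resolutions} constructs the resolutions. For our coefficient modules the terms of these resolutions are not acyclic. In Section~\ref{sec:shapiro} we handle this by splitting each resolution into eigenspaces, in most of which one term is acyclic. Section~\ref{sec:connectivity} deduces the vanishing results. In Sections~\ref{sec:AB} and~\ref{sec:C} we run the induction in the opposite direction, carrying a non-zero class along a sequence of simple modules. These modules are described by beads on a circle. In characteristic zero the circle would be a line, and the extra syzygies arise from beads that travel all the way round.

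Several ingredients have precedents. For $M_n$ the exact sequence that we use is due to Bouc~\cite{Bou}, and the central element that splits it is the Laplacian studied in \cite{Bou,FH,DW}. Filtrations like that of Proposition~\ref{prop:resolution}, and their refinement by eigenvalues, are standard in the representation theory of Brauer categories; see Brundan~\cite{Bru17}. Links between classical invariant theory and determinantal syzygies in characteristic zero are developed by Sam--Snowden--Weyman~\cite{SSW}. The simple modules that we follow are those of Wenzl~\cite{Wen} and Kleshchev~\cite{Kle96}. The main new steps are the vanishing result of Theorem~\ref{thm:vanishing}, and Lemmas~\ref{lem:seam} and~\ref{lem:far}, which take a bead across the far side of the circle.

\section{Brauer categories}\label{sec:brauer}

In this section we introduce the category and the modules that we will work with. Fix $N=t-1\geq1$, a commutative ring $k$ and a unit $q\in k$. The parameter $q$ is what will allow us to treat small primes.

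\begin{defn}[The quantised oriented Brauer category]
The objects of $\cB$ are the finite words in $\up$ and $\dn$. The morphisms are $k$-linear combinations of framed oriented tangles, modulo three relations:
\begin{itemize}
\item a positive crossing minus a negative crossing equals $q-q^{-1}$ times their oriented smoothing;
\item a positive curl equals $q^N$;
\item a split unknot with zero framing equals $q^{N-1}+q^{N-3}+\dots+q^{1-N}$.
\end{itemize}
\end{defn}

This is a ribbon category. When $q=1$ it is the oriented Brauer category with loop value $N$. \emph{Left} and \emph{right modules} are covariant and contravariant linear functors from $\cB$ to $k$-modules.

Call a tangle \emph{layered} if, drawn in a disc, it consists of straight chords at distinct heights. A \emph{cup} is a strand with both ends on the target word. Let $J(w',w)\subseteq\Hom(w',w)$ be the span of the morphisms that factor through a word shorter than $w$. We use the following basis theorem; see \cite{DDS} and the triangular decomposition in~\cite{Bru17}.

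\begin{thm}\label{thm:basis}
Any choice of one layered tangle for each oriented matching of the endpoints is a basis of $\Hom(w',w)$. Those chosen tangles that have a cup are a basis of $J(w',w)$.
\end{thm}

Let $\cH_a$ be the Hecke algebra of $\fS_a$, with generators $T_i$ satisfying $(T_i-q)(T_i+q^{-1})=0$.

\begin{defn}
Put $w_{a,b}=\dn^b\up^a$, and define the right module
\[
\Delta_{a,b}=\Hom(-,w_{a,b})/J(-,w_{a,b}).
\]
We set $\Delta_{a,b}=0$ if $a$ or $b$ is negative. The algebra $\cH_a\otimes\cH_b$ acts on $\Delta_{a,b}$ by braiding the upward and the downward strands. Both sets of strands are numbered from the middle of $w_{a,b}$ outwards.
\end{defn}

Now let $k$ be a field. Let $V$ be the vector representation of Lusztig's quantum group of $\mathfrak{gl}_N$, or of the algebraic group $GL_N$ if $q=1$. The Reshetikhin--Turaev functor sends a word $w$ to the corresponding tensor product $V^w$ of copies of $V$ and $V^\ast$. It preserves the ribbon twist $\theta$, which acts on the Weyl module of highest weight $\eta$ as the scalar $q^{\gamma(\eta)}$, where
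\begin{equation}\label{eq:twist}
\gamma(\eta)=\sum_{s=1}^N\eta_s(\eta_s+N+1-2s).
\end{equation}

\begin{defn}[The coefficient modules]
For $0\leq j\leq N$, let $\Lambda^j$ be the Weyl module of highest weight $(1^j,0^{N-j})$. Define the left module $L_j$ by $L_j(w)=\Hom(\Lambda^j,V^w)$.
\end{defn}

Thus $L_0(w)$ is the space of invariants of $V^w$. Its dimension is independent of $k$ and $q$; see~\cite{DPS}.

\begin{prop}\label{prop:koszul}
Let $q=1$ and $m,n\geq a$. Then $\Tor^\cB_d(\Delta_{a,a},L_0)$ is a direct summand of $\Tor_d^{k[X]}(k[X]/I_t,k)_a$. When $t=2$ it is isomorphic to $\widetilde H_{d-1}(M_{a,a};k)$.
\end{prop}

\begin{proof}
Put $w=w_{a,a}$. Consider the complex of right modules given in degree $d$ by $\bigoplus_\sigma\Hom(-,w-\sigma)$, where $\sigma$ runs over the sets of $d$ disjoint cups on $w$, and $w-\sigma$ is the word formed by the other letters. The differential is the alternating sum of the maps that take one cup out of $\sigma$ and attach it to the diagram. At an object $w'$ this complex splits as a sum over the diagrams $w'\to w$. The summand of a diagram is the augmented chain complex of the simplex on its set of cups, which is acyclic unless there are no cups. So we have a projective resolution of $\Delta_{a,a}$, and the $\Tor$-groups are the homology of $\bigoplus_\sigma L_0(w-\sigma)$.

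By the fundamental theorems of invariant theory, which hold in all characteristics~\cite{DP}, the ring $k[X]/I_t$ is the ring of $GL_N$-invariants of $m$ covectors and $n$ vectors, with the entries of $X$ acting as the contractions. Hence $\bigoplus_\sigma L_0(w-\sigma)$ is the part of the Koszul complex of $k[X]/I_t$ that has degree one in each of the first $a$ rows and columns, and degree zero in the others. If $N=1$ then each $L_0(w-\sigma)$ is $k$, and we obtain the augmented chain complex of $M_{a,a}$, graded by the number of edges.
\end{proof}

\section{Branching rules}\label{sec:branching}

Let $\ell\geq3$. This section applies in two settings.
\begin{itemize}
\item The field is $\C$, and $q^2$ has order $\ell$. We put $x_1=1$ and $x_{n+1}=T_nx_nT_n$, and write $\langle i\rangle=q^{2i}$ for $i\in\Z/\ell$.
\item The field is $\F_p$, with $\ell=p$ and $\cH_n=\F_p\fS_n$. We put $x_n=\sum_{s<n}(s\ n)$, and write $\langle i\rangle=i$.
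\end{itemize}
Let $E$ and $F$ denote restriction and induction between $\cH_n$ and $\cH_{n-1}$. Multiplication by $x_n$, on the left and on the right respectively, gives endomorphisms $x$ of these functors. Their generalised $\langle i\rangle$-eigenspaces are exact biadjoint functors $E_i$ and $F_i$, with $E=\bigoplus_iE_i$ and $F=\bigoplus_iF_i$.

Every $\cH_n$-module is a sum of block components, indexed by \emph{contents} $c=(c_i)_{i\in\Z/\ell}$. Here $c_i$ is the number of $x_1,\dots,x_n$ that have eigenvalue $\langle i\rangle$. The contents that occur count the boxes of each residue in a partition of $n$, where the \emph{residue} of a box is its column minus its row, modulo $\ell$. The functor $F_i$ adds the $i$-th unit vector $\alpha_i$ to the content, and $E_i$ subtracts it.

For a simple module $D$, let $\varepsilon_i(D)$ and $\varphi_i(D)$ be the largest powers of $E_i$ and $F_i$ that do not kill $D$. For the next theorem see \cite[Chapters~9 and~11]{Kle05} in the second setting, and \cite{Bru98} and \cite[Proposition~5.20 and Section~7.2]{CR} in the first.

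\begin{thm}\label{thm:branching}
Let $D$ be a simple module of content $c$.
\begin{enumerate}
\item The operators $e_i,f_i$ induced on the complexified Grothendieck group satisfy the Chevalley--Serre relations of $\widehat{\mathfrak{sl}}_\ell$, and
\[
\varphi_i(D)-\varepsilon_i(D)=\delta_{i,0}+c_{i-1}-2c_i+c_{i+1}.
\]
\item Suppose that $\varphi=\varphi_i(D)>0$. The head and socle of $F_iD$ are isomorphic to one simple module $\tilde f_iD$, which has multiplicity $\varphi$ and satisfies $\varphi_i(\tilde f_iD)=\varphi-1$. Every other composition factor has $\varphi_i<\varphi-1$. The endomorphism ring of $F_iD$ is $k[x]/(x-\langle i\rangle)^\varphi$. The same holds for $E_i$ and $\varepsilon_i$, with an operator $\tilde e_i$ inverse to $\tilde f_i$.
\item The simple modules $D^\lambda$ are indexed by the $\ell$-regular partitions. List the addable \textup{(}$+$\textup{)} and removable \textup{(}$-$\textup{)} boxes of $\lambda$ of residue $i$ from the bottom row upwards, and repeatedly cancel adjacent pairs $-+$. There remain $\varphi_i$ signs $+$ followed by $\varepsilon_i$ signs $-$. The operator $\tilde f_i$ adds the box of the last $+$, and $\tilde e_i$ removes that of the first $-$.
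\end{enumerate}
\end{thm}

We will use two special cases of (2). If $(\varepsilon_i(D),\varphi_i(D))=(0,1)$, then $F_iD$ is simple and $E_iF_iD\cong D$. If $\varphi_i(D)=2$, then every non-zero nilpotent endomorphism of $F_iD$ has the socle as its image.

\begin{defn}
Let $1\leq\rho<\ell$. A partition $\lambda$ is \emph{$\rho$-cylindric} if it has at most $\rho$ rows and the numbers $b_s=\lambda_s+1-s$ satisfy $b_1-b_\rho<\ell$. The residues of $b_1,\dots,b_\rho$ are then distinct. We call them the \emph{beads} of $\lambda$, and write $S(\lambda)\subseteq\Z/\ell$ for the set of beads.
\end{defn}

\begin{lem}\label{lem:beads}
Let $\lambda$ be $\rho$-cylindric, put $S=S(\lambda)$ and $D=D^\lambda$, and let $i\in\Z/\ell$. Put $\kappa=1$ if $i=-\rho$, and $\kappa=0$ otherwise.
\begin{enumerate}
\item If $i\in S$ and $i+1\notin S$, then $\varepsilon_i(D)=0$ and $\varphi_i(D)=1+\kappa$. The module $\tilde f_iD$ belongs to the $\rho$-cylindric partition obtained by moving a bead from $i$ to $i+1$.
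\item If both or neither of $i$ and $i+1$ lie in $S$, then $\varepsilon_i(D)=0$ and $\varphi_i(D)=\kappa$.
\item If $i\notin S$ and $i+1\in S$, then $E_iD$ is zero or is the simple module of the $\rho$-cylindric partition obtained by moving a bead from $i+1$ to $i$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first $\rho$ rows, an addable box of residue $i$ can only lie in the row with $b_s\equiv i$, and a removable one only in the row with $b_s\equiv i+1$. The one other candidate is the box of residue $-\rho$ in row $\rho+1$, which is addable if and only if $\lambda_\rho>0$. If $\kappa=1$ and $\lambda_\rho=0$, then $b_\rho\equiv i+1$. So whenever $b_\rho\not\equiv i+1$, row $\rho+1$ contributes exactly $\kappa$ signs $+$. This gives (1), and (2) when neither position is occupied.

Suppose that both are occupied. Either the two beads come from consecutive integers $b_s$ and $b_{s-1}$, in which case their rows contribute nothing and $b_\rho\not\equiv i+1$; or $b_1\equiv i$ and $b_\rho=b_1+1-\ell$. In the second case the list of signs is $+^\kappa-+$ if $\lambda_\rho>0$, and is $+$, with $\kappa=1$, if $\lambda_\rho=0$. This completes (2). In (3) there is at most one sign $-$. Finally, moving a bead to a vacant neighbouring position keeps the residues distinct, and so preserves the inequality $b_1-b_\rho<\ell$.
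\end{proof}

\section{Inductive resolutions}\label{sec:resolutions}

In this section we resolve $\Delta_{a,b}$ by releasing one node; compare \cite[Section~4]{BHP23}. We write $E',F'$ and $E'',F''$ for restriction and induction in the first and second factors of $\cH_a\otimes\cH_b$. For a module $M$, we write $M(-\dn)$ for the module $w\mapsto M(w\dn)$, and similarly for the other ways of adding a letter.

\begin{prop}\label{prop:resolution}
Over any ring $k$, for $a\geq1$ and $b\geq1$ respectively, there are exact sequences of right modules
\begin{gather*}
0\to F''\Delta_{a-1,b-1}\to\Delta_{a-1,b}(-\dn)\to E'\Delta_{a,b}\to0,\\
0\to F'\Delta_{a-1,b-1}\to\Delta_{a,b-1}(\up-)\to E''\Delta_{a,b}\to0.
\end{gather*}
They are linear over $\cH_{a-1}\otimes\cH_b$ and $\cH_a\otimes\cH_{b-1}$ respectively.
\end{prop}

\begin{proof}
We treat the first sequence; the second is obtained by working at the other end of the word. Bending the last strand identifies $\Hom(w\dn,w_{a-1,b})$ with $\Hom(w,w_{a,b})$. By Theorem~\ref{thm:basis} this identifies $\Delta_{a-1,b}(w\dn)$ with the quotient of $\Hom(w,w_{a,b})$ by the layered tangles that have a cup avoiding the last node. This quotient maps onto $\Delta_{a,b}(w)$. The kernel has a basis of layered tangles with exactly one cup, which ends at the last node, and we may choose this cup to be the highest strand.

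Let $z\colon w_{a-1,b-1}\to w_{a,b}$ be the tangle with a cup that joins the two outermost nodes and passes over all other strands. It commutes with $\cH_{a-1}\otimes\cH_{b-1}$, so $h\otimes g\mapsto h\circ z\circ g$ defines a map from $F''\Delta_{a-1,b-1}$ to the kernel. The $b$ braids that carry the leftmost strand over $0,1,\dots,b-1$ of its neighbours are a basis of $\cH_b$ over $\cH_{b-1}$. Our map therefore sends a basis to the basis just described.
\end{proof}

Our first application compares roots of unity with positive characteristic. Let $\ell\geq N+2$ be a power of $p$. Choose $\zeta\in\C$ of order $\ell$ if $p$ is odd, and of order $2\ell$ if $p=2$, so that $\zeta^2$ has order $\ell$.

\begin{prop}\label{prop:specialise}
If $\Tor_d^\cB(\Delta_{a,a},L_0)$ is non-zero for $(k,q)=(\C,\zeta)$, then it is non-zero for $(k,q)=(\F_p,1)$.
\end{prop}

\begin{proof}
Work over the discrete valuation ring $\cO=\Z[\zeta]_{(\zeta-1)}$, with $q=\zeta$. Its residue field is $\F_p$, where $\zeta$ becomes $1$. The module $\Delta_{0,0}$ is representable, and adding a letter is an exact operation that preserves representable modules. Proposition~\ref{prop:resolution} and induction on $a+b$ thus give a finite resolution $P_\ast\to\Delta_{a,a}$ by finite sums of representable modules. At each object it is a finite exact sequence of free $\cO$-modules, so it remains exact after any change of rings.

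Define $L_0^\cO(w)$ by intersecting the invariants over $\Q(\zeta)$ with the standard $\cO$-lattice in $V^w$. This is a left module whose values are saturated sublattices. Its reduction therefore embeds in the module $L_0$ over $\F_p$, and equals it by a count of dimensions. So $P_\ast\otimes_\cB L_0^\cO$ is a finite complex of finitely generated free $\cO$-modules that computes both sets of $\Tor$-groups after change of rings. The ranks of its differentials can only fall on reduction to $\F_p$.
\end{proof}

\section{Refining Shapiro's lemma}\label{sec:shapiro}

We now tensor the resolutions with the coefficient modules. A form of Shapiro's lemma identifies the middle terms, and a central element then splits the result into pieces indexed by residues.

For a complex $K$ in non-negative homological degrees and a simple module $D$, we write $\Ext^d(K,D)$ for the maps $K\to D[d]$ in the derived category. Let $K_D$ be the component of $K$ in the block of $D$. We will use the following standard fact:
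\begin{equation}\label{eq:edge}
H_{d'}(K_D)=0\text{ for all }d'<d\quad\Longrightarrow\quad\Ext^d(K,D)=\Hom(H_d(K),D).
\end{equation}

\subsection{Determinantal syzygies}
Take $(k,q)=(\C,\zeta)$ as above. For $0\leq a-b\leq N$ define a complex of $\cH_a\otimes\cH_b$-modules
\[
K(a,b)=\Delta_{a,b}\otimes^{\mathbf L}_\cB L_{a-b},
\]
and write $H_d(a,b)$ for its homology. Thus $K(0,0)=\C$. Let $\Omega_{a,b}$ be the central element $q^{N(a+b)}\,x_1\cdots x_a\otimes x_1\cdots x_b$.

\begin{lem}\label{lem:casimir}
If the twist $\theta$ acts on a left module $L$ as a scalar, then $\Omega_{a,b}$ acts on $\Tor_\ast^\cB(\Delta_{a,b},L)$ as the same scalar.
\end{lem}

\begin{proof}
The twist of $w_{a,b}$ is the product of $\Omega_{a,b}$ with the double braiding of $\dn^b$ and $\up^a$. Smoothing a crossing of an upward with a downward strand gives an element of $J$, so this double braiding acts trivially on $\Delta_{a,b}$. Let $P_\ast\to L$ be a projective resolution. By naturality of $\theta$, the element $\Omega_{a,b}$ acts on $\Delta_{a,b}\otimes_\cB P_\ast$ as $1\otimes\theta$. The chain map $\theta$ of $P_\ast$ lifts a scalar, and so is homotopic to that scalar.
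\end{proof}

For $i\in\Z/\ell$ put $i^\ast=-N-i$.

\begin{prop}\label{prop:triangles}
Let $j=a-b$, with $0\leq j\leq N$, and let $i\in\Z/\ell$.
\begin{enumerate}
\item Suppose that $a\geq1$, and that $i\neq-N$ or $j=N$. There is an exact triangle
\[
F''_{i^\ast}K(a-1,b-1)\to Q\to E'_iK(a,b)\xrightarrow{\ \partial\ }F''_{i^\ast}K(a-1,b-1)[1],
\]
where $Q=K(a-1,b)$ if $j\geq1$ and $i=1-j$, and $Q=0$ otherwise. On homology, $\partial$ intertwines the endomorphism $x$ of $E'_i$ with the endomorphism $q^{-2N}x^{-1}$ of $F''_{i^\ast}$.
\item Suppose that $b\geq1$, and that $i\neq1$ or $j=0$. There is an exact triangle
\[
F'_iK(a-1,b-1)\to Q\to E''_{i^\ast}K(a,b)\to F'_iK(a-1,b-1)[1],
\]
where $Q=K(a,b-1)$ if $j<N$ and $i=-j$, and $Q=0$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
The operation $L\mapsto L(-\up)$ is exact and sends $\Hom(w,-)$ to $\Hom(w\dn,-)$. Resolving $L$ by sums of representable modules gives Shapiro's lemma in the form
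\[
M(-\dn)\otimes_\cB^{\mathbf L}L\simeq M\otimes_\cB^{\mathbf L}L(-\up).
\]
So the first sequence of Proposition~\ref{prop:resolution} yields an exact triangle
\[
F''K(a-1,b-1)\to\Delta_{a-1,b}\otimes_\cB^{\mathbf L}L_j(-\up)\to E'K(a,b)\to .
\]
We have $L_j(w\up)=\Hom(\Lambda^j\otimes V^\ast,V^w)$. The module $\Lambda^j\otimes V^\ast$ has a Weyl filtration. Its factors are $\Lambda^{j-1}$, present when $j\geq1$, and the module $W$ of highest weight $(1^j,0,\dots,0,-1)$, present when $j<N$. Put $\gamma=\gamma(1^j)$. By~\eqref{eq:twist} their twists are $q^{\gamma-N-2+2j}$ and $q^{\gamma+N}$. When both are present these differ, because $0<N+1-j<\ell$, and so the filtration splits.

Now let the central element $q^{\gamma-N}\Omega_{a-1,b}^{-1}$ act on the triangle. By Lemma~\ref{lem:casimir} it acts on homology as follows: as $q^{-2N}x^{-1}$ on the first term; as $q^{2(1-j)}$ and $q^{-2N}$ on the summands of the second term that come from $\Lambda^{j-1}$ and $W$; and as $x$ on the third term. Taking its generalised $q^{2i}$-eigenspace proves (1).

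For (2) we use the second sequence and the module $V\otimes\Lambda^j$. Its factors are $\Lambda^{j+1}$, when $j<N$, and the module of highest weight $(2,1^{j-1})$, when $j\geq1$. Their twists are $q^{\gamma+N-2j}$ and $q^{\gamma+N+2}$. The element $q^{\gamma-N}\Omega_{a,b-1}^{-1}$ acts on the corresponding summands with the eigenvalues $\langle(-j)^\ast\rangle$ and $\langle1^\ast\rangle$, and the rest of the argument is unchanged.
\end{proof}

\subsection{Matching complexes}\label{sec:matching-triangles}
Let $p$ be odd, and work in the second setting of Section~\ref{sec:branching}. Let $K(n)$ be the augmented chain complex of $M_n$ over $\F_p$, graded by the number of edges, so that $H_dK(n)=\widetilde H_{d-1}(M_n;\F_p)$ and $K(0)=\F_p$. The proof of Proposition~\ref{prop:koszul} identifies its homology with $\Tor$-groups over the unoriented Brauer category with loop value $1$. Here the inductive resolution can be seen directly on chains. Sorting the matchings by the partner of the vertex $n$ gives an exact sequence of complexes of $\fS_{n-1}$-modules
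\begin{equation}\label{eq:bouc}
0\to K(n-1)\to EK(n)\to FK(n-2)[1]\to0 .
\end{equation}

\begin{lem}\label{lem:laplacian}
The sum $Z_n=x_1+\dots+x_n$ of all transpositions acts as zero on $H_\ast K(n)$.
\end{lem}

\begin{proof}
Define $\chi(\sigma)=\sum_ee\wedge\sigma$, summed over the edges disjoint from the matching $\sigma$. Then $(\partial\chi+\chi\partial)\sigma$ is the sum of $\tau\sigma$ over the transpositions $\tau$ that move an unmatched vertex or exchange the ends of an edge of $\sigma$. The remaining transpositions cancel in pairs: if $\{a,b\}$ and $\{a',b'\}$ are edges of $\sigma$, then $(a\ a')\sigma=-(b\ b')\sigma$. Hence $\partial\chi+\chi\partial=Z_n$.
\end{proof}

It follows that $-Z_{n-1}$ acts on the homology of the three terms of~\eqref{eq:bouc} as $0$, $x$ and $-x$. Taking generalised eigenspaces gives the following.

\begin{prop}\label{prop:matching-triangles}
For $i\neq0$ we have $E_iK(n)\simeq F_{-i}K(n-2)[1]$. There is an exact triangle
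\[
F_0K(n-2)\to K(n-1)\to E_0K(n)\to F_0K(n-2)[1].
\]
\end{prop}

\section{High connectivity}\label{sec:connectivity}

In this section we bound the degrees in which a given block can have homology. We begin with the estimate needed for chessboard complexes.

\begin{lem}\label{lem:chess-vanishing}
Let $N=1$. If $H_d(a,b)$ has a non-zero component of content $c$ for the first factor $\cH_a$, then $a-d\leq c_0$.
\end{lem}

\begin{proof}
We use induction on $a+b$, the case $a=b=0$ being clear. Let $H$ be the component. If $a=b+1$, choose $i$ with $E'_iH\neq0$ and apply Proposition~\ref{prop:triangles}(1). Either $i=0$ and $H_d(a-1,b)$ has a component of content $c-\alpha_0$, or $H_{d-1}(a-1,b-1)$ has one of content $c-\alpha_i$. If $a=b>0$, choose $i$ with $E''_{i^\ast}H\neq0$ and apply Proposition~\ref{prop:triangles}(2). Either $H_d(a,b-1)$ has a component of content $c$, or $H_{d-1}(a-1,b-1)$ has one of content $c-\alpha_i$. In all four cases the inequality follows from the inductive hypothesis.
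\end{proof}

We turn to matching complexes. Write $p=2h+1$. For a content $c$ with $n=\sum_ic_i$, let $G_r(c)$ be the component of content $c$ in $H_{(n-r)/2}K(n)$. Thus $r$ counts the unmatched vertices. Proposition~\ref{prop:matching-triangles} gives isomorphisms and exact sequences
\begin{gather}
E_iG_r(c)\cong F_{-i}G_r(c-\alpha_i-\alpha_{-i})\qquad(i\neq0),\label{eq:G1}\\
G_{r-1}(c-\alpha_0)\to E_0G_r(c)\to F_0G_r(c-2\alpha_0).\label{eq:G2}
\end{gather}

\begin{thm}\label{thm:vanishing}
If $G_r(c)\neq0$, then $c_j=c_{-j}\geq r-j$ for $0\leq j\leq h$. In particular,
\[
n\geq\sum_{j=-h}^h\max(r-|j|,0)=n_p(r).
\]
\end{thm}

\begin{proof}
If $n>0$, then some $E_iG_r(c)$ is non-zero. So \eqref{eq:G1}, \eqref{eq:G2} and induction on $n$ show that $c_j=c_{-j}$ for all $j$, and that $c_0\geq r$.

Fix $1\leq j\leq h$. Suppose that $G=G_r(c)\neq0$ and $c_j<r-j$, with $n$ as small as possible. By minimality, \eqref{eq:G1} shows that $E_iG=0$ for $i\neq0$, and \eqref{eq:G2} shows that $E_0G$ is a quotient of $G_{r-1}(c-\alpha_0)$. For $1\leq a<b\leq h$ the operators $e_b$ and $f_{-a}$ commute, so repeated use of~\eqref{eq:G1} gives
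\[
e_j\cdots e_1[G_{r-1}(c-\alpha_0)]=f_{-1}\cdots f_{-j}\Bigl[G_{r-1}\Bigl(c-\sum_{a=-j}^j\alpha_a\Bigr)\Bigr].
\]
The right side vanishes by minimality, since $c_j-1<(r-1)-j$. The same holds with all residues negated. Thus the class $g=[G]$ satisfies
\[
e_ig=0\quad(i\neq0),\qquad e_j\cdots e_1e_0g=0,\qquad e_{-j}\cdots e_{-1}e_0g=0 .
\]

We claim that $c_j=0$. If not, then by restricting $G$ step by step we find a non-zero vector $e_{\pm j}e_{a_s}\cdots e_{a_1}g$, where $a_1,\dots,a_s\in[-h,h]$ are all different from $\pm j$. By symmetry we may take the sign to be $+$. The operators $e_a$ with $|a|>j$ kill $g$ and commute with those having $|a|<j$, so none of them occurs.

The operators $e_a$ with $-j<a\leq j$ satisfy the Serre relations of type $A_{2j}$, since $2j<p$. They therefore define an action of the Lie algebra $\mathfrak n$ of strictly upper triangular matrices of size $2j+1$. The root vectors $e_{[b,j]}$ for the roots $\alpha_b+\dots+\alpha_j$ span an ideal of $\mathfrak n$, and each of them kills $g$. Indeed, this is clear for $b>0$. For $b=0$ we have $e_{[0,j]}g=\pm e_j\cdots e_0g=0$. For $b<0$ it follows by descending induction from $e_{[b,j]}=\pm[e_{[b+1,j]},e_b]$. So this ideal, which contains $e_j$, kills all of $U(\mathfrak n)g$. This contradiction proves the claim.

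A partition with no box of residue $\pm j$ lies inside the $j\times j$ square, so $c_0\leq j$. But $c_0\geq r>j$, which is a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:AB}

We work with $(k,q)=(\C,\zeta)$, and fix integers $1\leq u\leq v$ with $u+v+N=\ell$. We will carry the generator of $K(0,0)$ along a sequence of simple modules. Most steps use inductions that preserve simplicity. The following lemma deals with the step that does not.

\begin{lem}\label{lem:seam}
Let $i\neq-N$, and let $D_1,D_2$ be simple modules with $\varphi_i(D_1)=\varphi_{i^\ast}(D_2)=2$. If $D_1\boxtimes D_2$ is a quotient of $H_d(a,a)$, then $\tilde f_iD_1\boxtimes\tilde f_{i^\ast}D_2$ is a quotient of $H=H_{d+1}(a+1,a+1)$.
\end{lem}

\begin{proof}
Put $P_1=F_iD_1$ and $P_2=F_{i^\ast}D_2$. By Proposition~\ref{prop:triangles}(1) we have a surjection
\[
g\colon E'_iH\xrightarrow{\ \cong\ }F''_{i^\ast}H_d(a,a)\longrightarrow D_1\boxtimes P_2 .
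\]
Let $y=x-q^{2i}$, a nilpotent endomorphism of the functor $E'_i$. Then $g\circ y=(1\boxtimes y_2)\circ g$, where $y_2=q^{-2N}x^{-1}-q^{2i}$ is a non-zero nilpotent endomorphism of $P_2$. This composite is non-zero because $g$ is onto.

Let $g^\sharp\colon H\to P_1\boxtimes P_2$ be the adjoint of $g$. Under the adjunction, $y$ corresponds to a nilpotent endomorphism $y_1$ of $P_1$, and we obtain
\[
(y_1\boxtimes1)\circ g^\sharp=(1\boxtimes y_2)\circ g^\sharp\neq0 .
\]
By Theorem~\ref{thm:branching}(2), the image of this map lies in both $\soc P_1\boxtimes P_2$ and $P_1\boxtimes\soc P_2$. It is therefore the simple module $\soc P_1\boxtimes\soc P_2$.
\end{proof}

\begin{defn}
A \emph{state} consists of an $(N+u)$-cylindric partition $\lambda$ of $a$, an $(N+v)$-cylindric partition $\mu$ of $b$, and an integer $d$. We require that $0\leq a-b\leq N$, and that the sets
\[
S'=S(\lambda),\qquad S''=\{1-N-s: s\in S(\mu)\}
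\]
cover $\Z/\ell$. We label a position $\sA$ if it lies only in $S'$, $\sB$ if it lies only in $S''$, and $\sC$ if it lies in both. Put $D=D^\lambda\boxtimes D^\mu$. The state is \emph{live} if $\Ext^d(K(a,b),D)\neq0$. It is \emph{minimal} if $K(a,b)_D$ has no homology in degrees below $d$.
\end{defn}

Adding a box of residue $i$ to $\lambda$ moves an element of $S'$ from $i$ to $i+1$. Adding a box of residue $i^\ast$ to $\mu$ moves an element of $S''$ from $i+1$ to $i$. In both cases the number $\kappa$ of Lemma~\ref{lem:beads} equals $1$ exactly when $i=v$. So we may exchange the labels at $i$ and $i+1$ in three ways:
\[
\begin{array}{lll}
\sC\sB\to\sB\sC, &\text{adding a box to }\lambda, & (a,b,d)\to(a+1,b,d);\\
\sA\sC\to\sC\sA, &\text{adding a box to }\mu, & (a,b,d)\to(a,b+1,d);\\
\sA\sB\to\sB\sA, &\text{adding a box to each}, & (a,b,d)\to(a+1,b+1,d+1).
\end{array}
\]

\begin{prop}\label{prop:moves}
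Take a live state and put $j=a-b$. Each of the following moves at the positions $i,i+1$ produces a live state.
\begin{enumerate}
\item $\sC\sB\to\sB\sC$, if $j<N$ and $i=-j$.
\item $\sA\sC\to\sC\sA$, if $j>0$ and $i=1-j$.
\item $\sA\sB\to\sB\sA$, if $j=0$ and $i\neq v,-N$, or if $j=N$ and $i=-N$.
\item $\sA\sB\to\sB\sA$, if $j=0$ and $i=v$, provided that the old and new states are minimal.
\end{enumerate}
\end{prop}

\begin{proof}
In (1)--(3) we have $i\neq v$. By Lemma~\ref{lem:beads}(1), each new simple module is then obtained by applying $F_i$ or $F_{i^\ast}$ to the old one.

In (1) both positions lie in $S''$, so $E''_{i^\ast}D=0$ by Lemma~\ref{lem:beads}(2). Hence $\Ext^\ast(F''_{i^\ast}(-),D)=0$, and Proposition~\ref{prop:triangles}(1) gives
\[
\Ext^d(K(a+1,b),F'_iD)\cong\Ext^d(E'_iK(a+1,b),D)\cong\Ext^d(K(a,b),D).
\]
Case (2) follows in the same way from Proposition~\ref{prop:triangles}(2). In (3), Proposition~\ref{prop:triangles}(1) applies with $Q=0$, so
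\begin{align*}
\Ext^{d+1}(K(a+1,b+1),F'_iF''_{i^\ast}D)&\cong\Ext^d(F''_{i^\ast}K(a,b),F''_{i^\ast}D)\\
&\cong\Ext^d(K(a,b),E''_{i^\ast}F''_{i^\ast}D),
\end{align*}
and $E''_{i^\ast}F''_{i^\ast}D\cong D$. Case (4) follows from Lemma~\ref{lem:beads}(1), Lemma~\ref{lem:seam} and~\eqref{eq:edge}.
\end{proof}

\subsection{The sequence of states}\label{sec:walk}
We start from the live state with $\lambda=\mu=\emptyset$ and $d=0$. It has the label $\sC$ at the positions $1-N,\dots,0$. Whenever the $\sC$'s are in these positions, we record a state by the word formed by the labels at $1,\dots,u+v$. Note that $u+v\equiv-N$. The initial word is $\sB^v\sA^u$.

Suppose that the word has the form $\sB\,w\,\sA$. We can move the first letter through the $\sC$'s by $N$ moves of type (1), exchange it with the last letter by a move of type (3), and move that letter through the $\sC$'s by $N$ moves of type (2). The result is $\sA\,w\,\sB$. We call this sequence a \emph{passage}. It increases $d$ by $1$, and $a$ and $b$ by $N+1$. If we regard the word as cyclic, then a passage lets an $\sA$ step from the last place to the first, just as moves (3) and (4) let it step to the right elsewhere. After $s$ passages we have
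\begin{equation}\label{eq:degree}
a=b=d+Ns .
\end{equation}

First let each $\sA$, beginning with the last, take $u$ steps. Since $u\leq v$, this uses no move of type (4). It takes $u^2$ steps, of which $u$ are passages, and ends at $\sA^u\sB^v$. Then repeat the cycle
\[
\sA^u\sB^v\longrightarrow\sA^{u-1}\sB^v\sA\longrightarrow\sB\sA^{u-1}\sB^{v-1}\sA\longrightarrow\sA^u\sB^v .
\]
The three arrows consist of $v$ steps, $u-1$ steps and one passage, and the cycle contains one move of type (4). At the end of the $r$-th passage, for $r\geq u$, the value of $d$ is
\begin{equation}\label{eq:dr}
d_r=u^2+(r-u)(u+v)=(u+v)r-uv=r^2-(r-u)(r-v).
\end{equation}
All of these states are live, provided that the states before and after each move of type (4) are minimal.

\subsection{Proof of Theorem~\ref{thmB}}
Take $N=1$. Along the sequence, a box of residue $0$ is added to $\lambda$ exactly at the moves of type (1). So the content of $\lambda$ satisfies $c_0=a-d$, and every state is minimal by Lemma~\ref{lem:chess-vanishing}. Hence every state is live, and~\eqref{eq:edge} gives $H_{d_r}(d_r+r,d_r+r)\neq0$. The first claim follows from Propositions~\ref{prop:specialise} and~\ref{prop:koszul}. If $r>v$, then $d_r<r^2$, so the rational group vanishes by~\eqref{eq:lascoux} and Proposition~\ref{prop:koszul}. The last claim follows by universal coefficients.\qed

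\subsection{Proof of Theorem~\ref{thmA}}
Take $u=\lfloor(\ell-N)/2\rfloor$ and $v=\lceil(\ell-N)/2\rceil$, so that the integer $r$ in the statement is $v+1$. Let $\Sigma$ be the set of pairs $(d,a)$ with $a=d+Ns$ and $d\geq s^2$ for some $s\geq0$. By~\eqref{eq:lascoux} and Propositions~\ref{prop:koszul} and~\ref{prop:specialise}, it is enough to find $(d,a)\notin\Sigma$ with $a<r(r+N)$ and $H_d(a,a)\neq0$. Suppose that there is no such pair.

Consider a state just before or just after a move of type (4), and before the $r$-th passage. It follows $s$ passages, for some $s$ with $u\leq s<r$. Since $s+1\geq v$, equations \eqref{eq:degree} and~\eqref{eq:dr} give
\[
a<d_{s+1}+N(s+1)\leq(s+1)(s+1+N)\leq r(r+N).
\]
If $d'<d$ and $(d',a)\in\Sigma$, then $a=d'+Ns'$ with $s'>s$, which forces $a\geq(s+1)(s+1+N)$. So no such $d'$ exists, and our supposition shows that the state is minimal.

The state at the end of the $r$-th passage is therefore live. By~\eqref{eq:edge}, we have $H_{d'}(a,a)\neq0$ for $a=d_r+Nr$ and some $d'\leq d_r$. Since $d_r<r^2$, we have $a<r(r+N)$, so $(d',a)\in\Sigma$ by supposition. But then $a=d'+Ns'$ with $s'\geq r$, and so $a\geq r(r+N)$. This is a contradiction.\qed

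\begin{ex}
Suppose that $t+1$ is a power of $p$, and take $u=v=1$ and $r=2$. By Kurano's theorem~\cite{Kur}, the groups $\Tor_0$, $\Tor_1$ and $\Tor_2$ of $k[X]/I_t$ lie in degrees $0$, $t$ and $t+1$ for every field $k$. By Proposition~\ref{prop:specialise} the same holds for $H_0$, $H_1$ and $H_2$. The only move of type (4) goes from $(d,a)=(1,t)$ to $(2,t+1)$, so both states are minimal. The final state has $(d,a)=(3,2t+1)$. Hence $\beta_{3,2t+1}(\F_p)\neq0$ when $m,n\geq2t+1$, whereas $\beta_{3,2t+1}(\Q)=0$. For instance, the $3\times3$ minors of a $7\times7$ matrix have an extra syzygy in characteristic $2$.
\end{ex}

\section{Proof of Theorem~\ref{thmC}}\label{sec:C}

Theorem~\ref{thm:vanishing} gives the required vanishing, so it remains to construct classes. We keep the notation $p=2h+1$. In this section `cylindric' means $(h+1)$-cylindric, so that $\kappa=1$ exactly when $i=h$. We describe a cylindric module by the \emph{pattern} of occupied ($1$) and vacant ($0$) positions at $h,h+1,h+2$.

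\subsection{Crossing the far side}
For a cylindric module $Y$, put
\[
P(Y)=F_{h+1}F_hY,\qquad P'(Y)=F_hF_{h+1}Y .
\]

\begin{lem}\label{lem:common}
Let $Y$ have pattern $110$. No simple module $L$ with $E_hL=E_{h+1}L=0$ is a composition factor of both $P(Y)$ and $P'(Y)$.
\end{lem}

\begin{proof}
Suppose that $L$ is such a factor, with $Y$ as small as possible. Choose $a$ with $E_aL\neq0$. Then $a\neq h,h+1$, so $e_a$ commutes with $f_h$ and $f_{h+1}$. Hence $Y'=E_aY$ is non-zero, and each composition factor of $E_aL$ occurs in both $P(Y')$ and $P'(Y')$. By Lemma~\ref{lem:beads}, the module $Y'$ is cylindric, and is obtained by moving a bead from $a+1$ to $a$. There are three cases.
\begin{itemize}
\item If $a=h+2$, then $Y'$ has beads at $h+1$ and $h+2$. So $F_{h+1}Y'=0$ and $P'(Y')=0$, which is a contradiction.
\item If $a=h-1$ and $p>3$, then $Y'$ has pattern $010$. The module $F_{h+1}Y'$ is simple with pattern $001$, so $P'(Y')$ is simple and $[E_aL]=[P'(Y')]$. Since $e_{h+1}$ commutes with $e_a$, we get
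\[
0=e_{h+1}e_a[L]=f_he_{h+1}f_{h+1}[Y']=f_h[Y'].
\]
So $P(Y')=0$, which is a contradiction.
\item Otherwise $Y'$ has pattern $110$, and $e_a$ commutes with $e_h$ and $e_{h+1}$. Any composition factor of $E_aL$ is then a smaller counterexample.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lem:far}
Let $Y$ be cylindric with pattern $110$, and let $D=\tilde f_h\tilde f_{h+1}Y$, which is cylindric with pattern $011$. If $Y$ is a quotient of $H_dK(n)$, then $D$ is a quotient of $H_{d+1}K(n+2)$.
\end{lem}

\begin{proof}
Put $P=P(Y)$ and $P'=P'(Y)$. We first describe these modules. By Lemma~\ref{lem:beads}, the modules $F_hY$ and $F_{h+1}Y$ are simple, and $P'$ has simple head $D$, with $E_hD\neq0$ and $E_{h+1}D=0$. Theorem~\ref{thm:branching}(1) gives $\varepsilon_{h+1}(F_hY)=0$ and $\varphi_{h+1}(F_hY)=2$. So $P$ has simple head and socle, which are not killed by $E_{h+1}$, while $E_{h+1}$ kills $\rad P/\soc P$. Moreover $e_h[P]=[F_{h+1}Y]$, so exactly one composition factor of $P$, counted with multiplicity, is not killed by $E_h$.

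Simple $\fS_n$-modules are self-dual, so we may regard $Y$ as a submodule of $H^dK(n)$. We must embed $D$ in $H^{d+1}K(n+2)$. Deleting the edge $\{n+1,n+2\}$, and killing the matchings that do not contain it, induces a map $\iota\colon H^dK(n)\to H^{d+1}K(n+2)$. Define
\[
\psi\colon F^2Y=\F_p\fS_{n+2}\otimes_{\F_p\fS_n}Y\longrightarrow H^{d+1}K(n+2),\qquad g\otimes y\mapsto g\,\iota(y).
\]
The elements $s=(n+1\ \ n+2)$, $x_{n+1}$ and $x_{n+2}$ act on $F^2Y$ by right multiplication. The summands $P$ and $P'$ are the generalised eigenspaces of $(x_{n+1},x_{n+2})$ for the eigenvalues $(h,h+1)$ and $(h+1,h)$. The image of $\iota$ is fixed by $s$, and by Lemma~\ref{lem:laplacian} it is killed by $x_{n+1}+x_{n+2}=Z_{n+2}-Z_n$. So for $z\in F^2Y$ we have
\begin{equation}\label{eq:psi}
\psi(zs)=\psi(z),\qquad\psi\bigl(z(x_{n+1}+x_{n+2})\bigr)=0 .
\end{equation}
We draw three conclusions.

First, $\psi(P')\neq0$. The restriction of $\psi$ to $FY\subseteq F^2Y$ comes from the dual of the surjection in~\eqref{eq:bouc}, so it is injective on $F_{h+1}Y$ by Proposition~\ref{prop:matching-triangles}. Thus $\psi$ is non-zero on some $F_aF_{h+1}Y$, and~\eqref{eq:psi} forces $a=-(h+1)=h$.

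Second, $\psi(P')\subseteq\psi(P)$. The element $\xi=(x_{n+2}-x_{n+1})s-1$ satisfies $x_{n+1}\xi=\xi x_{n+2}$ and $x_{n+2}\xi=\xi x_{n+1}$, so $P'\xi\subseteq P$. By~\eqref{eq:psi} we have $\psi(z\xi)=\psi(z(x_{n+2}-x_{n+1}-1))$. The operator $x_{n+2}-x_{n+1}-1$ is invertible on $P'$, since its only eigenvalue is $-2$.

Third, $\psi(\soc P)=0$. As $F_hY$ is simple, $x_{n+1}$ acts on $P$ as the scalar $h$. So $x_{n+1}+x_{n+2}$ acts as $x_{n+2}-(h+1)$, whose image is $\soc P$ by Theorem~\ref{thm:branching}(2).

Now $P$ and $P'$ have different heads, so $\psi(P')$ is a proper submodule of $\psi(P)$. It is therefore a subquotient of $\rad P/\soc P$, as well as a non-zero quotient of $P'$. Let $R$ be the kernel of the surjection $\psi(P')\to D$. Then $E_{h+1}R=0$. Also $E_hR=0$, because $D$ accounts for the one factor of $P$ that $E_h$ does not kill. By Lemma~\ref{lem:common} we have $R=0$, and so $\psi(P')\cong D$.
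\end{proof}

\subsection{The first class}
For $U\subseteq\{1,\dots,h\}$, consider the set of beads
\[
S_U=U\cup\{h+1\}\cup\{1-s:1\leq s\leq h,\ s\notin U\}.
\]
The empty partition has beads $S_\emptyset$. Suppose that $D$ is a cylindric $\fS_n$-module with beads $S_U$ and content $c$, that $c_0=r=n-2d$, and that $D$ is a quotient of $H_dK(n)$. We claim that each of the following moves produces another module with these properties.
\begin{enumerate}
\item If $1\notin U$, apply $F_0$. This inserts $1$ into $U$, and increases $n$ and $r$ by $1$.
\item If $i\in U$ and $i+1\notin U$, with $i<h$, apply $F_iF_{-i}$. This replaces $i$ by $i+1$, and increases $n$ by $2$.
\item If $h\in U$, apply $\tilde f_h\tilde f_{h+1}$. This deletes $h$ from $U$, and increases $n$ by $2$.
\end{enumerate}
The new modules are cylindric by Lemma~\ref{lem:beads}, and the equation $c_0=r$ is preserved. By Theorem~\ref{thm:vanishing} this equation ensures that the block has no homology below degree $d$. So by~\eqref{eq:edge} we may replace $\Hom(H_dK(n),D)$ by $\Ext^d(K(n),D)$. In (1) we have $E_0D=0$, and Proposition~\ref{prop:matching-triangles} gives
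\[
\Ext^d(K(n+1),F_0D)\cong\Ext^d(K(n),D).
\]
In (2) it gives
\[
\Ext^{d+1}(K(n+2),F_iF_{-i}D)\cong\Ext^d(K(n),E_{-i}F_{-i}D)\cong\Ext^d(K(n),D).
\]
Case (3) is Lemma~\ref{lem:far}. This proves the claim.

Start from $K(0)$. For $r\leq h$ we pass from $U=\{1,\dots,r-1\}$ to $U=\{1,\dots,r\}$ by $r-1$ moves of type (2) and one of type (1), which increases $n$ by $2r-1$. From $U=\{1,\dots,h\}$ we return to the same set by one move of type (3), then $h-1$ moves of type (2), then one of type (1). This increases $r$ by $1$ and $n$ by $p$. Consequently, for every $r\geq0$,
\begin{equation}\label{eq:first}
G_r(c)\neq0\qquad\text{for the content with }c_j=\max(r-|j|,0),\quad|j|\leq h .
\end{equation}
This content has size $n_p(r)$.

\subsection{Completing the proof}
Let $n$ and $r$ be as in Theorem~\ref{thmC}, so that $r\geq1$ and $n_p(r)\leq n\leq n_p(r+2)-2$. By Theorem~\ref{thm:vanishing}, the complex $K(n)$ has no homology in degrees below $(n-r)/2$. We must show that it has homology in this degree. If $r\leq h$, then $n\geq r^2$, and this follows from Bouc's rational calculation.

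Suppose that $r>h$, and begin with the content~\eqref{eq:first}. Whenever $F_iG_r(c)\neq0$ for some $i\neq0$, the isomorphism~\eqref{eq:G1} shows that $G_r(c+\alpha_i+\alpha_{-i})\neq0$, and we replace $c$ by this new content. Each replacement increases the size by $2$ and keeps $c_0=r$. If the process never stops, we are done. Otherwise let $c$ be the final content. Every composition factor of $G_r(c)$ has $\varphi_i=0$ for all $i\neq0$. By Theorem~\ref{thm:branching}(1), the sequence $c_0,c_1,\dots,c_p=c_0$ is then concave. In particular $c$ is not the initial content. So $E_iG_r(c)\neq0$ for some $i\neq0$, by~\eqref{eq:G1}, and Theorem~\ref{thm:branching}(1) shows that the sequence is not constant. Hence $c_i\geq r+1$ for all $i\neq0$, and the size of $c$ is at least
\[
pr+p-1\ \geq\ pr+2p-h(h+1)-2\ =\ n_p(r+2)-2 .
\]
The process therefore passes through a content of size $n$, as required.\qed

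\begin{thebibliography}{DHSW03}

\bibitem[ABW81]{ABW} K. Akin, D. Buchsbaum and J. Weyman, \emph{Resolutions of determinantal ideals: the submaximal minors}, Adv. Math. 39 (1981).

\bibitem[And92]{And} J. L. Andersen, \emph{Determinantal rings associated with symmetric matrices: a counterexample}, Ph.D. thesis, University of Minnesota, 1992.

\bibitem[BH24]{BH} R. Boyd and R. Hepworth, \emph{The homology of the Temperley--Lieb algebras}, Geom. Topol. 28 (2024).

\bibitem[BHP21]{BHP21} R. Boyd, R. Hepworth and P. Patzt, \emph{The homology of the Brauer algebras}, Selecta Math. 27 (2021).

\bibitem[BHP23]{BHP23} R. Boyd, R. Hepworth and P. Patzt, \emph{The homology of the partition algebras}, Pacific J. Math. 327 (2023).

\bibitem[BLVZ94]{BLVZ} A. Bj\"orner, L. Lov\'asz, S. Vre\'cica and R. \v Zivaljevi\'c, \emph{Chessboard complexes and matching complexes}, J. London Math. Soc. 49 (1994).

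\bibitem[Bou92]{Bou} S. Bouc, \emph{Homologie de certains ensembles de 2-sous-groupes des groupes sym\'etriques}, J. Algebra 150 (1992).

\bibitem[Bru98]{Bru98} J. Brundan, \emph{Modular branching rules and the Mullineux map for Hecke algebras of type A}, Proc. London Math. Soc. 77 (1998).

\bibitem[Bru17]{Bru17} J. Brundan, \emph{Representations of the oriented skein category}, arXiv:1712.08953.

\bibitem[CR08]{CR} J. Chuang and R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).

\bibitem[DDS14]{DDS} R. Dipper, S. Doty and F. Stoll, \emph{The quantized walled Brauer algebra and mixed tensor space}, Algebr. Represent. Theory 17 (2014).

\bibitem[DHSW03]{DHSW} J.-G. Dumas, F. Heckenbach, D. Saunders and V. Welker, \emph{Computing simplicial homology based on efficient Smith normal form algorithms}, in Algebra, Geometry and Software Systems, Springer, 2003.

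\bibitem[DP76]{DP} C. De Concini and C. Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. 21 (1976).

\bibitem[DPS98]{DPS} J. Du, B. Parshall and L. Scott, \emph{Quantum Weyl reciprocity and tilting modules}, Comm. Math. Phys. 195 (1998).

\bibitem[DW02]{DW} X. Dong and M. Wachs, \emph{Combinatorial Laplacian of the matching complex}, Electron. J. Combin. 9 (2002).

\bibitem[EN62]{EN} J. Eagon and D. Northcott, \emph{Ideals defined by matrices and a certain complex associated with them}, Proc. Roy. Soc. London Ser. A 269 (1962).

\bibitem[FH98]{FH} J. Friedman and P. Hanlon, \emph{On the Betti numbers of chessboard complexes}, J. Algebraic Combin. 8 (1998).

\bibitem[Has90]{Has90} M. Hashimoto, \emph{Determinantal ideals without minimal free resolutions}, Nagoya Math. J. 118 (1990).

\bibitem[Has91]{Has91} M. Hashimoto, \emph{Resolutions of determinantal ideals: $t$-minors of $(t+2)\times n$ matrices}, J. Algebra 142 (1991).

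\bibitem[Jon09]{Jon09} J. Jonsson, \emph{Five-torsion in the homology of the matching complex on 14 vertices}, J. Algebraic Combin. 29 (2009).

\bibitem[Jon10]{Jon10} J. Jonsson, \emph{More torsion in the homology of the matching complex}, Experiment. Math. 19 (2010).

\bibitem[Kle96]{Kle96} A. Kleshchev, \emph{Completely splittable representations of symmetric groups}, J. Algebra 181 (1996).

\bibitem[Kle05]{Kle05} A. Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge University Press, 2005.

\bibitem[Kur89]{Kur} K. Kurano, \emph{The first syzygies of determinantal ideals}, J. Algebra 124 (1989).

\bibitem[Las78]{Las} A. Lascoux, \emph{Syzygies des vari\'et\'es d\'eterminantales}, Adv. Math. 30 (1978).

\bibitem[RR00]{RR} V. Reiner and J. Roberts, \emph{Minimal resolutions and the homology of matching and chessboard complexes}, J. Algebraic Combin. 11 (2000).

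\bibitem[RW90]{RW} J. Roberts and J. Weyman, \emph{A short proof of a theorem of M. Hashimoto}, J. Algebra 134 (1990).

\bibitem[SSW13]{SSW} S. Sam, A. Snowden and J. Weyman, \emph{Homology of Littlewood complexes}, Selecta Math. 19 (2013).

\bibitem[SW07]{SW} J. Shareshian and M. Wachs, \emph{Torsion in the matching complex and chessboard complex}, Adv. Math. 212 (2007).

\bibitem[Wac03]{Wac} M. Wachs, \emph{Topology of matching, chessboard, and general bounded degree graph complexes}, Algebra Universalis 49 (2003).

\bibitem[Wen88]{Wen} H. Wenzl, \emph{Hecke algebras of type $A_n$ and subfactors}, Invent. Math. 92 (1988).

\bibitem[Wey03]{Wey} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
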